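\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\uli}{\underline}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\con}{\mathsf{con}}
\newcommand{\fin}{\mathsf{Fin}}
\newcommand{\boxfin}{\mathsf{Boxfin}}
\newcommand{\pab}{\mathsf{PaB}}
\newcommand{\disc}{\mathsf{Disc}}
\newcommand{\id}{\textup{id}}
\newcommand{\map}{\textup{map}}
\newcommand{\rmap}{\mathbb R\textup{map}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\Aut}{\textup{Aut}}
\newcommand{\TOP}{\textup{TOP}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\Or}{\textup{O}}
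\newcommand{\Sing}{\textup{Sing}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sP}{\mathcal P}
\newcommand{\sX}{\mathcal X}

\title{Configuration categories and Pontryagin classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The configuration category of a manifold assembles all of its configuration spaces, together with the ways in which points can be forgotten or can collide. We show that it does not determine a closed manifold up to homeomorphism. In each dimension from $14$ on, there are infinitely many $2$-connected closed smooth manifolds with equivalent configuration categories which are distinguished by their first Pontryagin classes. The reason is a form of the Adams conjecture for the little disks operads, valid without truncation or localization.
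\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Manifolds and their configuration categories}
The configuration category $\con(M)$ of a manifold $M$ is an $\infty$-category over the category $\fin$ of finite sets \cite{Andrade}, \cite{BW}. Its fiber over a set with $k$ elements is the ordered configuration space of $k$ points in $M$, and its morphisms describe collisions. Boavida de Brito and Weiss \cite{BW} showed that the input of embedding calculus splits into two parts, the configuration category and the tangent bundle. The two are tied together by the little disks operad $E_n$, which is equivalent information to $\con(\RR^n)$.

We use this splitting to study the strength of $\con(M)$ as an invariant of $M$. Does it determine a closed manifold up to homeomorphism? It can certainly see more than the homotopy type, since configurations of two points already distinguish some homotopy equivalent lens spaces \cite{LS}. To our knowledge the question has been open. We answer it in the negative.

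Fix $n\ge 8$. For $a\in\ZZ\cong\pi_4B\SO(n)$ let $V_a$ be the corresponding vector bundle of rank $n$ on $S^4$, with sphere bundle $S(V_a)$. Put
\[ M_a=S(V_a)\times S^3 . \]
This is a $2$-connected closed smooth manifold of dimension $n+6$.

\begin{thm}\label{thm-main}
The configuration categories $\con(M_a)$ and $\con(M_b)$ are weakly equivalent over $\fin$ if and only if $a\equiv\pm b \pmod{24}$. The manifolds $M_a$ and $M_b$ are homeomorphic if and only if $a=\pm b$.
\end{thm}

In particular infinitely many homeomorphism types share the configuration category of $S^4\times S^{n-1}\times S^3$. No bound is imposed on the cardinality of configurations, and no primes are inverted. The earlier results of this kind that we know of concern different smooth structures on one topological manifold \cite{KnK}, \cite{KKM}; see remark~\ref{rem-disc}.

\subsection{Vector bundles and the little disks operad}
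Let $\Aut(E_d)$ be the space of derived automorphisms of $E_d$. A vector bundle of rank $d$ determines a family of little disks operads, and so there is a map
\[ \rho\colon B\Or(d)\lra B\Aut(E_d). \]
The binary operations of that family recover the underlying spherical fibration. Over spheres, and in large rank, the family retains little else. Let $b_i$ be the order of the image of the stable $J$-homomorphism in degree $4i-1$.

\begin{thm}\label{thm-operad}
\textup{(i)} If $m\ge2$ and $d\ge 2m+2$, then the homomorphism from $\pi_jB\SO(2m)$ to $\pi_jB\Aut(E_d)$ has finite image for every $j$.

\textup{(ii)} For fixed $i\ge1$ and sufficiently large $d$, the image of $\pi_{4i}B\SO(d)\cong\ZZ$ in $\pi_{4i}B\Aut(E_d)$ has order $b_i$ if $i$ is odd, and order $b_i$ or $2b_i$ if $i$ is even. For $i=1$ the order is $24$ whenever $d\ge8$.
\end{thm}

The proof follows Sullivan's approach to the Adams conjecture \cite{Sullivan}. It uses the Galois symmetries of the completed little disks operads constructed by Boavida de Brito and Horel \cite{BH1}. Analogues of (i) for the \emph{rationalized} operad were known before; see remark~\ref{rem-rational}.

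\subsection{From operads to closed manifolds}
Theorem~\ref{thm-operad} is about local configuration data. The following turns it into a global statement.

\begin{thm}\label{thm-bundles}
Let $B$ be a closed smooth manifold and $Q\to B$ a principal circle bundle. Let $V$ and $V'$ be vector bundles of rank $n\ge2$ on $B$ which determine homotopic maps $B\to B\Aut(E_n)$. Then
\[ \con(S(V)\times_BQ)\simeq\con(S(V')\times_BQ) \]
over $\fin$.
\end{thm}

\begin{proof}[Proof of theorem~\ref{thm-main}]
A reflection of $S^4$ gives a diffeomorphism $M_a\cong M_{-a}$. If $a\equiv b \pmod{24}$, then $V_a$ and $V_b$ determine homotopic maps to $B\Aut(E_n)$ by theorem~\ref{thm-operad}. We apply theorem~\ref{thm-bundles} with $B=S^4\times S^2$, taking the vector bundles from the first factor and the Hopf bundle from the second. The result is $\con(M_a)\simeq\con(M_b)$.

For the converse statements, note that the stable tangent bundle of $M_a$ is the pullback of $V_a$. Hence $p_1(M_a)$ is $2a$ times a generator of $H^4(M_a;\ZZ)\cong\ZZ$. By the topological invariance of rational Pontryagin classes \cite{Novikov}, the homeomorphism type of $M_a$ determines $|a|$. An equivalence of configuration categories restricts in cardinality one to a homotopy equivalence $M_a\simeq M_b$. This respects the stable tangent spherical fibrations \cite{Atiyah}. The spherical fibration of $M_a$ defines a homomorphism from $\pi_4(M_a)/\textup{torsion}\cong\ZZ$ to $\pi_3^s\cong\ZZ/24$ which takes a generator to $\pm a$. Therefore $a\equiv\pm b\pmod{24}$.
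\end{proof}

\subsection{Further applications}
\subsubsection*{Higher Pontryagin classes.}
The group $\TOP(d)$ of homeomorphisms of $\RR^d$ acts on $\con(\RR^d)$, so that $\rho$ extends to $B\TOP(d)$. Write $\Aut(E_d)/\TOP(d)$ for the homotopy fiber of the extension.

\begin{cor}\label{cor-pont}
Let $i\ge1$ and $d\ge 2i+4$. There is a vector bundle of rank $d$ on $S^{4i}$ with $p_i\neq0$ whose family of little disks operads is trivial. Consequently the class $p_i\in H^{4i}(B\TOP(d);\QQ)$ does not come from $B\Aut(E_d)$, and $\pi_{4i}(\Aut(E_d)/\TOP(d))$ has an element of infinite order.
\end{cor}

\begin{proof}
The class $p_i$ is nonzero on $\pi_{4i}B\SO(2i+2)$. Apply theorem~\ref{thm-operad} with $m=i+1$.
\end{proof}

Together with theorem~\ref{thm-bundles}, this shows that none of the rational Pontryagin classes is determined by the configuration category of a closed manifold.

\subsubsection*{Structure spaces.}
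Krannich and Kupers \cite{KK1} showed that for $d\ge5$ the $\disc$-structure space of $D^d$ is not contractible, and that its base point component agrees with that of $\Omega^{d+1}(\Aut(E_d)/\TOP(d))$. By corollary~\ref{cor-pont}, its homotopy group in degree $4i-d-1$ has an element of infinite order whenever $d+1<4i\le 2d-8$.

\subsection*{Outline}
Section~\ref{sec-con} sets up a model for configuration categories and states what we need from \cite{BW} and \cite{BWprod}. In section~\ref{sec-galois} we prove theorem~\ref{thm-operad} after completion at a prime, with bounds which do not depend on the prime. The completions are removed in section~\ref{sec-integral}. Sections~\ref{sec-bundle} and~\ref{sec-hopf} contain the proof of theorem~\ref{thm-bundles}; they are independent of the two sections before them. Two technical lemmas are kept in an appendix.

\section{Configuration categories}\label{sec-con}

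\subsection{Conventions}
The objects of $\fin$ are the sets $\uli k=\{1,\dots,k\}$ for $k\ge0$. As in \cite[\S2 and App.~B]{BW}, we represent $\infty$-categories over $\fin$ by fiberwise complete Segal spaces over the nerve $N\fin$. Weak equivalences between these are the degreewise ones. To check that a map of Segal spaces is a weak equivalence, it is enough to look at degree $0$ and at the homotopy fibers of the target maps.

A simplicial space $X$ over $N\fin$ amounts to a diagram of spaces $X(\sigma)$ indexed by the simplices $\sigma$ of $N\fin$. We write $\Aut(X)$ for its space of derived automorphisms over $N\fin$. A \emph{homotopy functor} is a simplicially enriched functor which preserves weak equivalences. Such a functor induces maps between spaces of the form $B\Aut(-)$, and these are compatible with the maps which classify continuous group actions. Singular complexes and geometric realizations are mostly suppressed.

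\subsection{The patch model}
Let $T$ be a closed disk, possibly a point. Let $E\to T$ be a fiber bundle whose fiber $F$ is a smoothable $n$-manifold without boundary. A \emph{patch} is an open subset of $E$ which is homeomorphic over $T$ to $T\times\RR^n$. A \emph{multipatch} is a list $W=(W_1,\dots,W_k)$ of disjoint patches. We also write $W$ for their union.

Define a category object in simplicial sets as follows. A $q$-simplex of objects is a multipatch in the bundle $\Delta^q\times E\to\Delta^q\times T$. There is one morphism $W\to W'$ if $W\subset W'$, and none otherwise. A morphism determines a map of index sets. Hence the nerve is a simplicial space over $N\fin$, which we denote by $\con(E/T)$.

The space of objects over $\uli k$ is the quotient of the space of fiberwise embeddings $T\times\uli k\times\RR^n\to E$ by the free action of $\map(T,\TOP(n))^k$. By Kister's theorem \cite{Kister} it is weakly equivalent to the configuration space $\emb(\uli k,F)$. The target map is a simplicial fiber bundle whose fiber over a vertex $W$ is $\con(W/T)_0$. It follows that $\con(E/T)$ is a fiberwise complete Segal space, that its invertible morphisms are those which cover bijections, and that restriction to a point of $T$ is a weak equivalence.

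For a manifold $M$ we put $\con(M)=\con(M/\textup{point})$. If $M$ is Riemannian, then the Riemannian model of \cite[\S3]{BW}, in which the patches are geodesic balls, maps to this one. The map is a weak equivalence in degree $0$ and on the fibers of the target maps. So our model agrees with those of \cite{BW}, and the comparison respects isometries.

\subsection{Operads and modules}
An operad $P$ in spaces is \emph{reduced} if $P(\uli 0)$ and $P(\uli 1)$ are weakly contractible. For a right $P$-module $R$ let $\sC_R$ be the topological category with object space $\coprod_kR(\uli k)$, whose space of morphisms over $f\colon\uli k\to\uli\ell$ is
\[ R(\uli\ell)\times\prod_{i\in\uli\ell}P(f^{-1}(i)). \]
The target map is the projection and the source map is the action. In particular we can take $R=P$.

\begin{thm}[{\cite[\S7]{BW}}]\label{thm-passage}
For reduced operads $P$ and $Q$, the map of derived mapping spaces $\rmap(P,Q)\to\rmap_\fin(N\sC_P,N\sC_Q)$ is a weak equivalence.
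\end{thm}

The interiors of little disks are patches in the open unit ball. This gives an $\Or(n)$-equivariant weak equivalence $N\sC_{E_n}\simeq\con(\RR^n)$. We may therefore identify $B\Aut(E_n)$ with $B\Aut(\con(\RR^n))$, as spaces under $B\Or(n)$.

\subsection{Conservatization and products}
Let $\Lambda$ be the conservatization functor of \cite[\S8.3]{BW}. It is a homotopy functor on simplicial spaces over $N\fin$, with the following properties.
\begin{itemize}
\item[-] Each value $(\Lambda Y)(\sigma)$ is, naturally in $Y$, weakly equivalent to the realization of a multisimplicial space whose terms are values $Y(\sigma')$.
\item[-] For a Segal space $Y$, the value $(\Lambda Y)(\uli k)$ is the classifying space $|Y_{\uli k}|$. Here $Y_{\uli k}$ is the part of $Y$ lying over $\uli k$ and its identity morphism.
\item[-] There is a natural derived map $Y\to\Lambda Y$. It is a weak equivalence if $Y$ is the configuration category of a manifold.
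\end{itemize}
We write $(Y\downarrow y)$ for the over category of an object $y$. The next lemma isolates an argument from \cite[\S8.5]{BW}.

\begin{lem}\label{lem-criterion}
Let $Y$ be a fiberwise complete Segal space and $g\colon Y\to\con(M)$ a map over $N\fin$. Suppose that the induced maps
\[ \Lambda Y\to\con(M),\qquad \Lambda(Y\downarrow y)\to(\con(M)\downarrow g(y)) \]
are weak equivalences in degree $0$, for all objects $y$. Then $\Lambda Y\to\con(M)$ is a weak equivalence.
\end{lem}

\begin{proof}
A morphism $y\to y'$ which covers an identity becomes invertible in $\con(M)$. So it induces a map $\Lambda(Y\downarrow y)\to\Lambda(Y\downarrow y')$ which is a weak equivalence in degree $0$. This condition is called property beta in \cite[\S8.4]{BW}. It is shown there to imply that $\Lambda Y$ is a Segal space and that $\Lambda(Y\downarrow y)\to(\Lambda Y\downarrow y)$ is a weak equivalence in degree $0$. Every component of $(\Lambda Y)_0$ contains an object of $Y$. Hence $\Lambda Y\to\con(M)$ is a weak equivalence on all homotopy fibers of the target maps, as well as in degree $0$.
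\end{proof}

Let $\boxfin$ be the category of diagrams $\uli r\leftarrow\uli k\to\uli s$ in $\fin$ in which both maps are surjective and $\uli k\to\uli r\times\uli s$ is injective. For $X$ and $X'$ over $N\fin$, let $X\boxtimes X'$ be the pullback of $X\times X'$ along the map $N\boxfin\to N\fin\times N\fin$ given by $(\uli r,\uli s)$. We regard it as a simplicial space over $N\fin$ by means of $\uli k$. Each of its values is a finite disjoint union of products $X(\sigma)\times X'(\sigma')$.

\begin{thm}[\cite{BWprod}]\label{thm-product}
There is a weak equivalence
\[ \Lambda(\con(M)\boxtimes\con(M'))\simeq\con(M\times M'), \]
natural in $M$ and $M'$.
\end{thm}

In particular, for $d\ge n$ the map $B\Or(n)\to B\Aut(E_d)$ factors through $B\Aut(E_n)$.

\section{Galois symmetries and line bundles}\label{sec-galois}

\subsection{Preview}
Fix a prime $p$ and an integer $u$ prime to $p$. We show that the $p$-completed family of little disks operads of a vector bundle does not change when a complex line bundle summand $L$ is replaced by $L^{\otimes u}$. The equivalence comes from the Galois action on $E_2$, carried to higher dimensions by theorem~\ref{thm-product} as in \cite{BH1}. What we add is its interaction with rotations.

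\subsection{Completions}
Call a space \emph{$p$-finite} if it has finitely many components and finitely many nontrivial homotopy groups, all of them finite $p$-groups. For a space or a tower of spaces $Z$, let $Z^\wedge$ be the homotopy limit of its pro-$p$ completion, that is, of the system of all $p$-finite spaces under $Z$. We need two standard facts \cite{Morel}, \cite{Sullivan}.
\begin{itemize}
\item[-] A map from a space $Z$ to a tower $(Z^r)$ induces a weak equivalence of completions if $\operatorname{colim}_rH^*(Z^r;\FF_p)\to H^*(Z;\FF_p)$ is an isomorphism. We call such a map a \emph{cohomology equivalence}.
\item[-] If $Z$ is simply connected with finitely generated homotopy groups, then $Z\to Z^\wedge$ is the usual $p$-completion. So $\pi_jZ^\wedge\cong\pi_jZ\otimes\ZZ_p$.
\end{itemize}
Diagrams of spaces are completed objectwise. For $n\ge3$ we obtain a map
\[ \hat\rho_p\colon B\SO(n)\xrightarrow{\ \rho\ }B\Aut(\con(\RR^n))\lra B\Aut(\con(\RR^n)^\wedge). \]

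\subsection{Power maps}
We write $[u]$ for the self-map of the classifying space of a torus induced by the $u$-th power map.

\begin{prop}\label{prop-power}
For $w\ge1$, the restriction of $\hat\rho_p$ from $B\SO(2+w)$ to $B\SO(2)\times B\SO(w)$ is freely homotopic to its composition with $[u]\times\id$.
\end{prop}

\begin{proof}
Let $\pab$ be the operad in groupoids of parenthesized braids, with a point in arity $0$. Its automorphism groups in arity $k$ are the pure braid groups $P_k$. It is related to the fundamental groupoid operad of $E_2$ by a zigzag of aritywise equivalences, and $N\pab\simeq E_2$ since the spaces $E_2(\uli k)$ are aspherical \cite[Ch.~5, 6]{Fresse}.

The rotation action on $E_2$ induces an action of the fundamental groupoid of $\SO(2)$ on that of $E_2$. Restrict this to the equivalent subgroupoid $\pi_1\SO(2)=\ZZ$. The generator then acts by the full twist $\tau$, which is a natural automorphism of the identity functor in each arity and is compatible with operad composition. Such a structure passes along equivalences. Therefore $E_2$ with its rotation action is equivalent to $N\pab$ with the action of the simplicial group $K=N\ZZ\simeq\SO(2)$ defined by $\tau$.

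Let $\pab^r$ be obtained from $\pab$ by dividing all automorphism groups by the $r$-th terms of their lower $p$-central series. This construction is functorial and preserves products. So we have a tower of operads with an action of $K$, whose automorphism groups are finite $p$-groups. The maps from $N\pab(\uli k)$ to the towers $(N\pab^r(\uli k))_r$ are cohomology equivalences. This is the known fact that $P_k$ has the same mod $p$ cohomology as its pro-$p$ completion; see \cite{BH1}.

The absolute Galois group of $\QQ$ acts on the profinite completion of $\pab$. It fixes objects, and it acts on the completion of $P_2\cong\ZZ$ by the cyclotomic character \cite{Drinfeld}, \cite{Horel}. Hence it acts on the tower $(\pab^r)$. Choose an element $\gamma$ whose $p$-adic cyclotomic character is $u$. Then $\gamma(\tau)=\tau^u$ in arity $2$. The same follows in all arities, because every object of higher arity is a composite of objects of arity $2$. In other words, $\gamma$ is an isomorphism from the tower $(N\pab^r)$ with its given $K$-action to the same tower with the action pulled back along $u\colon K\to K$.

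Now put
\[ Z=\Lambda(N\sC_{N\pab}\boxtimes\con(\RR^w)),\qquad Z^r=\Lambda(N\sC_{N\pab^r}\boxtimes\con(\RR^w)). \]
The group $K\times\SO(w)$ acts on both. By theorem~\ref{thm-product}, $Z$ is equivalent to $\con(\RR^{2+w})$ with its action of $\SO(2)\times\SO(w)$. Each map $Z(\sigma)\to(Z^r(\sigma))_r$ is a cohomology equivalence. Indeed, before applying $\Lambda$ this follows from the K\"unneth theorem. It survives $\Lambda$ because the cohomology spectral sequence of a simplicial space lies in the first quadrant and filtered colimits are exact.

So $Z^\wedge$ is equivariantly equivalent to the completion of the tower $(Z^r)$. On the latter, $\gamma$ gives an equivalence between the action of $K\times\SO(w)$ and its pullback along $u\times\id$. This is the required homotopy.
\end{proof}

The homotopy moves the base point along a loop determined by $\gamma$. We can cancel that loop if there is a spare plane.

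\begin{cor}\label{cor-based}
Let $n=2m+2\ge4$ and let $T^m\subset\SO(2m)\subset\SO(n)$ be the standard torus. The restriction of $\hat\rho_p$ to $BT^m$ is homotopic, as a based map, to its composition with $[u]$.
\end{cor}

\begin{proof}
Let $c$ be the restriction of $\hat\rho_p$ to $BT^{m+1}$, and let $[u]_j$ be the self-map of $BT^{m+1}$ which applies $[u]$ in the $j$-th factor only. Proposition~\ref{prop-power} gives a homotopy from $c$ to $c[u]_1$. Let $s$ be the class of the loop traced by the base point. Permutations of the factors of $T^{m+1}$ are conjugations in the connected group $\SO(n)$, so they do not change the based homotopy class of $c$. Hence for every $j$ there is a homotopy from $c$ to $c[u]_j$ with the same loop class $s$.

Using these for $j=1,\dots,m$ and restricting to $BT^m$, we get a homotopy from $c|BT^m$ to $(c|BT^m)[u]$ with loop class $s^m$. The map $[u]_{m+1}$ is the identity on $BT^m$. So the case $j=m+1$ gives a homotopy from $c|BT^m$ to itself with loop class $s$. Run this one backwards $m$ times first.
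\end{proof}

\subsection{Bundles on spheres}
In the next proposition $n=2m+2$, and $\hat\rho_p$ is applied after including $\SO(2m)$ in $\SO(n)$.

\begin{prop}\label{prop-spheres}
\textup{(a)} Let $x\in\pi_jB\SO(2m)$, where $j\ge4$ is even. There is an integer $N\ge1$ such that $\hat\rho_p(Nx)=0$ for all primes $p$.

\textup{(b)} Let $x\in\pi_{4i}B\SO(2m)$ be the realification of a generator of $\tilde K(S^{4i})$. If $m$ is sufficiently large, then $\hat\rho_p(b_ix)=0$ for all primes $p$. For $i=1$ we can take $m=3$.
\end{prop}

\begin{proof}
(a) Let $q\colon Y\to S^j$ be the bundle with fiber $\SO(2m)/T^m$ associated with $x$. Then $xq$ lifts to a map $t\colon Y\to BT^m$. Fiber and base have cells in even dimensions only, so $q$ is surjective on $H_j$.

Choose two distinct primes $u_1,u_2$ which do not divide the order of the Weyl group. For $u\in\{u_1,u_2\}$ there is an unstable Adams operation $\psi^u$, a self-map of $B\SO(2m)$ which is compatible with $[u]$ on $BT^m$ \cite{Sullivan}, \cite{Wilkerson}. It acts on $\pi_j\otimes\QQ$ by $u^{j/2}$. If $u\ne p$, then corollary~\ref{cor-based} gives based homotopies
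\[ \hat\rho_p\,x\,q\simeq\hat\rho_p\,t\simeq\hat\rho_p\,[u]\,t\simeq\hat\rho_p\,\psi^u x\,q . \]
Lemma~\ref{lem-puppe} provides an integer $D\ge1$, depending only on $q$, such that $\hat\rho_p$ annihilates $D(\psi^ux-x)$. Let $e$ be the exponent of the torsion subgroup of $\pi_jB\SO(2m)$. Then $e(\psi^ux-x)=e(u^{j/2}-1)x$. So we can take
\[ N=De(u_1^{j/2}-1)(u_2^{j/2}-1). \]

(b) Let $Y=(S^2)^{2i}$ and let $q\colon Y\to S^{4i}$ be the collapse to the top cell. Here lemma~\ref{lem-puppe} holds with $D=1$. Let $L_1,\dots,L_{2i}$ be the Hopf line bundles of the factors. The group $K(Y)$ is spanned by the line bundles $\bigotimes_kL_k^{a_k}$. Each of them has a complement in a trivial bundle which is again a sum of line bundles, since $\bigotimes_k(L_k^{a_k}\oplus L_k^{-a_k})$ is trivial. So every element of $\tilde K(Y)$ is stably a sum of line bundles.

For large $m$ it follows that $xq$ lifts to $t\colon Y\to BT^m$ in such a way that $[u]t$ is a lift of $(u^{2i}x)q$. The second assertion holds because the Adams operation $\psi^u$ multiplies $\tilde K(S^{4i})$ by $u^{2i}$. As in (a), we conclude that $\hat\rho_p$ annihilates $(u^{2i}-1)x$ for every $u$ prime to $p$. The greatest common divisor of these integers $u^{2i}-1$ is the $p$-primary part of $b_i$ \cite{Adams}, \cite{Quillen}.

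For $i=1$ we can use the bundle $(L_1L_2)^u\oplus L_1^u\oplus L_2^u$ directly. Its class $w_2$ vanishes, so as a real bundle it is pulled back from $S^4$. Its class $p_1$ is $2u^2$ times a generator. Hence it is classified by $(u^2x)q$ for a generator $x$ of $\pi_4B\SO(6)$.
\end{proof}

\section{Removing the completions}\label{sec-integral}

\subsection{Truncations}
We use the following results of G\"oppl and Weiss \cite{GW}. For a reduced operad $Q$, the space $\rmap(E_n,Q)$ is the homotopy limit of a tower of spaces $\rmap_{\le k}(E_n,Q)$, formed from the operations of arity at most $k$. The term with $k=1$ is contractible. A homotopy fiber of the map from the $k$-th term to the preceding one is, naturally in $Q$, the space of derived $\Sigma_k$-equivariant diagonal fillers in a square
\begin{equation}\label{eqn-layer}
\begin{array}{ccc}
\partial E_n(\uli k) & \lra & Q(\uli k)\\[1mm]
\downarrow & & \downarrow\\[1mm]
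E_n(\uli k) & \lra & \holim_{S\subsetneq\uli k}Q(S).
\end{array}
\end{equation}
The left-hand column is equivalent to the boundary inclusion of the Fulton-MacPherson manifold. In particular it is equivalent to a finite free $\Sigma_k$-CW pair.

Arguments similar to the next one appear in \cite{BH2} and \cite[\S7]{KK1}.

\begin{lem}\label{lem-finite}
Let $n\ge3$ and let $R$ be $\QQ$ or $\ZZ_p$. Let $E_n\to Q$ be a map of reduced operads which is, accordingly, a rationalization or a $p$-completion in each arity. For $j\ge3$ and finite $k$, the group $\pi_j\rmap_{\le k}(E_n,E_n)$ based at the identity is finitely generated, and
\[ \pi_j\rmap_{\le k}(E_n,E_n)\otimes R\;\cong\;\pi_j\rmap_{\le k}(E_n,Q). \]
\end{lem}

\begin{proof}
Call a map $X\to X'$ \emph{good} if, for every base point in $X$ and every $j\ge2$, the group $\pi_jX$ is finitely generated and the map identifies $\pi_jX'$ with $\pi_jX\otimes R$. The finitely generated $R$-modules form a full subcategory of abelian groups which is closed under kernels, cokernels and extensions. Also $R$ is flat over $\ZZ$. By the Mayer-Vietoris sequence and the five lemma, good maps are closed under homotopy pullbacks.

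The maps $E_n(S)\to Q(S)$ are good. The space of fillers in~\eqref{eqn-layer} is built from the spaces $Q(S)$ by finitely many homotopy pullbacks. So $E_n\to Q$ induces good maps between the layers of the two towers. The lemma follows by induction on $k$, using the long exact sequences of the towers. For $j\ge3$ these involve the homotopy groups of the layers in degrees $\ge2$ only.
\end{proof}

\subsection{Passing to the limit}
Let $E_n^\QQ$ be the rationalization of $E_n$, where $n\ge3$. Fresse, Turchin and Willwacher \cite{FTW} showed that the homotopy groups of $\rmap(E_n,E_n^\QQ)$ in positive degrees, based at the standard map, are the homology groups of Kontsevich's graph complex $\textup{GC}^2_n$. In this complex a connected graph with $v$ vertices and $e$ edges has degree $(n-1)e-n(v-1)$. The homology is the direct sum of two parts \cite[\S3]{Willwacher}.
\begin{itemize}
\item[-] One part is spanned by the polygons with $v\equiv2n+1\pmod 4$ vertices. These have degree $n-v$.
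\item[-] The other comes from graphs whose vertices all have valence $\ge3$. Such a graph has first Betti number $g\ge2$ and $v\le2g-2$. So its degree $g(n-1)-v+1$ is at least $2n-3$.
\end{itemize}
Therefore
\begin{equation}\label{eqn-vanish}
\pi_j\rmap(E_n,E_n^\QQ)=0\quad\text{if $n$ and $j$ are even and } 0<j<2n-3 .
\end{equation}

\begin{prop}\label{prop-hasse}
Let $n$ and $j$ be even, with $4\le j<2n-3$. An element of $\pi_jB\Aut(E_n)$ is zero if its image in $\pi_jB\Aut(\con(\RR^n)^\wedge)$ is zero for every prime $p$.
\end{prop}

\begin{proof}
Regard the element as a class $y\in\pi_{j-1}\rmap(E_n,E_n)$, and write $A_k$ for $\rmap_{\le k}(E_n,E_n)$.

Completion preserves finite products of the spaces $E_n(S)$. So the objectwise completion of the dendroidal nerve of $E_n$ satisfies the Segal condition, and is the nerve of a reduced operad $E_n^\wedge$ up to weak equivalence \cite{CM}. The values of $N\sC_P$ are among the values of the dendroidal nerve of $P$ \cite[\S7.4]{BW}. Hence $N\sC_{E_n^\wedge}\simeq\con(\RR^n)^\wedge$. By the hypothesis and theorem~\ref{thm-passage}, the class $y$ maps to zero in $\pi_{j-1}\rmap(E_n,E_n^\wedge)$. By lemma~\ref{lem-finite}, its image in the finitely generated group $\pi_{j-1}A_k$ vanishes after tensoring with $\ZZ_p$, for every $p$. So that image is zero.

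The Milnor sequence now places $y$ in $\lim^1_k\pi_jA_k$. By lemma~\ref{lem-finite} and the Milnor sequence again, $\lim_k(\pi_jA_k\otimes\QQ)$ is a quotient of the group in~\eqref{eqn-vanish}. So it is zero. These vector spaces are finite dimensional, and therefore each $k$ admits a $k'\ge k$ such that $\pi_jA_{k'}\otimes\QQ\to\pi_jA_k\otimes\QQ$ is zero. The image of $\pi_jA_{k'}$ in $\pi_jA_k$ is then finite. Hence the tower $(\pi_jA_k)$ satisfies the Mittag-Leffler condition, and $y=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-operad}]
By theorem~\ref{thm-product} it is enough to prove the upper bounds for $d=n=2m+2$. The group $\pi_jB\SO(2m)$ is finitely generated, and it is finite unless $j$ is even and $4\le j\le4m-4$. In those cases $j<2n-3$. So (i) follows from proposition~\ref{prop-spheres}(a) and proposition~\ref{prop-hasse}.

In the same way, $\rho$ annihilates the element $b_ix$ of proposition~\ref{prop-spheres}(b). Here $x$ generates $\pi_{4i}B\SO$ if $i$ is odd, and is twice a generator if $i$ is even. This gives the upper bounds in (ii). For the lower bound, let $\Aut(E_d)$ act on $E_d(\uli 2)\simeq S^{d-1}$. This shows that the $J$-homomorphism factors through $\rho$, so that the order of the image is a multiple of $b_i$.
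\end{proof}

\begin{rem}\label{rem-rational}
The real homotopy type of the $\SO(d)$-action on $E_d$ was determined by Khoroshkin and Willwacher \cite{KW}. Their description involves only the Euler class or the top Pontryagin class. Vanishing results for the rationalized operad also play a role in the work of Krannich and Kupers on Pontryagin-Weiss classes \cite{KK2}. In view of lemma~\ref{lem-finite}, a rational vanishing result shows that a class has finite order in each truncation. It gives no bound on these orders, and so it does not exclude that the class has infinite order in $\pi_*B\Aut(E_d)$. The uniform bound is the contribution of section~\ref{sec-galois}.
\end{rem}

\section{The configuration category of a fiber bundle}\label{sec-bundle}

\subsection{Statement}
In this section we extend theorem~\ref{thm-product}, in a weaker form, from products to bundles.

\begin{prop}\label{prop-bundle}
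Let $B$ and $F$ be smooth manifolds without boundary, $G$ a Lie group acting on $F$ and $P\to B$ a principal $G$-bundle. The weak equivalence class of $\con(P\times_GF)$ depends only on $B$ and on the homotopy class of
\[ B\lra BG\lra B\Aut(\con(F)). \]
\end{prop}

We obtain $\con(P\times_GF)$ as the conservatization of a category which visibly depends only on these data. That category is a twisted variant of the wreath product in \cite[\S2.4.4]{Lurie}.

\subsection{Patches over disks}
We need slightly more generality. Let $B$ be a manifold, possibly with boundary. Let $M\to B$ be a fiber bundle whose fibers are smoothable manifolds of a fixed dimension, without boundary. The fiber may depend on the component of $B$. Write $M^\circ$ for the part of $M$ over the interior of $B$. Let $\sD(B)$ be the poset of those subsets of $B$ which are finite disjoint unions of closed disks of codimension zero.

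Define a category object in simplicial sets, with nerve $Y(M/B)$, as follows. A $q$-simplex of objects is a pair $(U,W)$. Here $U\in\sD(B)$, and $W=(W_1,\dots,W_k)$ is a list of disjoint subsets of $\Delta^q\times M$, each of which is a patch over $\Delta^q\times D$ for some component $D$ of $U$. There is one morphism $(U,W)\to(U',W')$ if $U\subset U'$ and $W\subset W'$, and none otherwise. The reference map to $N\fin$ takes $(U,W)$ to $\uli k$.

As before, the target map is a simplicial fiber bundle. A morphism is invertible precisely when $U=U'$ and it covers a bijection. So $Y(M/B)$ is a fiberwise complete Segal space. Restricting $W$ to the interior of $U$ defines a map over $N\fin$,
\[ g\colon Y(M/B)\lra\con(M^\circ). \]

\begin{lem}\label{lem-wreath}
The map $g$ induces a weak equivalence $\Lambda Y(M/B)\to\con(M^\circ)$.
\end{lem}

\begin{proof}
Write $Y=Y(M/B)$. For a vertex $(U,W)$, the map of over categories induced by $g$ is $Y(W/U)\to\con(W^\circ)$. This is another instance of $g$. By lemma~\ref{lem-criterion} it is therefore enough to show, for all bundles $M\to B$ and all $k$, that
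\[ |Y_{\uli k}|\lra|\con(M^\circ)_{\uli k}| \]
is a weak equivalence. Here $Y_{\uli k}$ is the nerve of a simplicial poset. Let $\sJ$ be the poset of its $0$-simplices. We show that $|\sJ|$ maps to both sides by weak equivalences.

For the right-hand side we use lemma~\ref{lem-cover} with $T$ a point. Let $x\in\emb(\uli k,M^\circ)$. Consider the pairs $(U,W)\in\sJ$ such that $x_j\in W_j^\circ$ for all $j$. To construct one, take small disjoint disks about the images of the $x_j$ in $B$, one for each image point. Then take small product neighborhoods of the $x_j$ over these disks. The pair so obtained can be made smaller than any finite number of given ones. Thus the hypothesis of the lemma holds.

For the left-hand side, let $\sD_k$ be the poset of pairs $(U,\alpha)$, where $U\in\sD(B)$ and $\alpha\colon\uli k\to\pi_0U$. It is ordered by the inclusions which respect $\alpha$. In the notation of lemma~\ref{lem-cover}, restriction of patches makes
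\[ (U,\alpha)\;\mapsto\prod_{D\in\pi_0U}\sP(M|_D,\alpha^{-1}(D)) \]
into a contravariant functor from $\sD_k$ to simplicial posets. In each simplicial degree, $Y_{\uli k}$ is its Grothendieck construction. By Thomason's theorem \cite{Thomason}, the inclusion $|\sJ|\to|Y_{\uli k}|$ is the homotopy colimit of products of maps of the form $|\sP_0|\to|\sP|$. These are weak equivalences by lemma~\ref{lem-cover}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-bundle}]
Regard the map $B\to B\Aut(\con(F))$ as a functor $\sX$ from the $\infty$-groupoid $B$ to $\infty$-categories over $\fin$. For $U\in\sD(B)$ let $\sX(U)$ be the limit of the underlying $\infty$-categories over $U$. This is the product of the $\sX(D)$ for the components $D$ of $U$, and it is contravariant in $U$. Form the Grothendieck construction over $\sD(B)$. An object consists of a set $U$ and objects $x_D$ of the $\sX(D)$, and we send it to the disjoint union of the finite sets underlying the $x_D$. The resulting $\infty$-category over $\fin$ depends only on $B$ and on the homotopy class of $\sX$. By lemma~\ref{lem-wreath}, it remains to identify it with $Y(M/B)$, where $M=P\times_GF$.

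A limit over a contractible space commutes with every functor. So for a disk $D$ we have, naturally in $D$,
\[ \sX(D)\simeq\Gamma(D;P)\times_G\con(F), \]
where $\Gamma(D;P)$ is the space of sections of $P$ over $D$. A section trivializes $M|_D$, and so turns a multipatch in $F$ into a multipatch over $D$. This gives a natural map $\Gamma(D;P)\times_G\con(F)\to\con(M|_D/D)$. It is a weak equivalence, as we see by restricting both sides to a point of $D$. Finally $Y(M/B)$ is the Grothendieck construction of $U\mapsto\prod_D\con(M|_D/D)$, except that the patches are numbered jointly instead of disk by disk. That difference does not affect the $\infty$-category over $\fin$.
\end{proof}

\section{Hopf manifolds}\label{sec-hopf}

\subsection{Preview}
Let $F=S^{n-1}\times S^1$, where $S^1=\RR/\ZZ$, with the evident action of $\Or(n)\times S^1$. We show that $\con(F)$ can be manufactured from the operad $E_n$ alone.

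\begin{prop}\label{prop-hopf}
The map $B\Or(n)\times BS^1\to B\Aut(\con(F))$ factors up to homotopy through $\rho\times\id\colon B\Or(n)\times BS^1\to B\Aut(E_n)\times BS^1$.
\end{prop}

An operation with one marked input can be regarded as a configuration in an annulus. Composition at the marked input stacks annuli, and the cyclic bar construction closes up the stack. This picture is familiar from factorization homology \cite{AF}. We give details because we need the equivariance.

\subsection{A cyclic bar construction}
For a reduced operad $P$ and a finite set $S$ put $U_P(S)=P(S\sqcup\{*\})$. This is a right $P$-module. Composition at the input $*$ gives associative and unital products $U_P(S)\times U_P(S')\to U_P(S\sqcup S')$. So there is a cyclic space $B_\bullet(U_P)(S)$ with
\[ B_r(U_P)(S)=\coprod_{S=S_0\sqcup\dots\sqcup S_r}U_P(S_0)\times\dots\times U_P(S_r). \]
The face operator $d_i$ multiplies the $i$-th factor with the next one in the cyclic order. Let $H_P(S)$ be the realization. A point with barycentric coordinates $s_0,\dots,s_r$ and factors $u_0,\dots,u_r$ can be pictured as a labeled configuration in $S^1$, with label $u_i$ at $s_0+\dots+s_{i-1}$. Labels are multiplied when points collide, and unit labels may be dropped. The circle acts by rotation.

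The spaces $H_P(S)$ form a right $P$-module with a circle action. Thus $P\mapsto N\sC_{H_P}$ is a functor from reduced operads to simplicial spaces over $N\fin$ with a circle action. It becomes a homotopy functor if we first replace $P$ by $|\Sing\,P|$. For $P=E_n$ the replacement makes no difference, since the degeneracy operators are closed cofibrations. Proposition~\ref{prop-hopf} is therefore a consequence of the following lemma.

\begin{lem}\label{lem-hopf}
There is a zigzag of $(\Or(n)\times S^1)$-equivariant weak equivalences over $N\fin$ relating $N\sC_{H_{E_n}}$ to $\con(F)$.
\end{lem}

\begin{proof}
Identify $\RR^n\smallsetminus0$ with $S^{n-1}\times\RR$ using the \emph{height} $-\log|x|$. Let $U\subset U_{E_n}$ consist of the operations whose marked disk is centered at $0$. If that disk has radius $e^{-t}$, then the other disks lie in the annulus $S^{n-1}\times[0,t]$. We call $t$ the \emph{length} of the operation. The subspaces $U(S)$ are preserved by the products, by the module structure and by $\Or(n)$. The inclusions $U(S)\to U_{E_n}(S)$ are homotopy equivalences, and the unit is a nondegenerate base point of $U(\emptyset)\cong[0,\infty)$. So we may replace $H_{E_n}$ by $H=|B_\bullet(U)|$.

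\emph{The comparison map.} Take a point of $H(\uli k)$, with labels of length $t_\theta$ at finitely many points $\theta\in S^1$. Put $\ell=1+\sum t_\theta$. Let $\varphi\colon\RR\to\RR$ be the increasing function which has slope $1/\ell$, jumps by $t_\theta/\ell$ at each lift of $\theta$, and satisfies
\[ \int_0^1(\varphi(y)-y)\,dy=0. \]
Then $\varphi(y+1)=\varphi(y)+1$. Map the annulus at $\theta$ to $F$, by the identity on $S^{n-1}$ and the increasing affine map from $[0,t_\theta]$ to the interval skipped by $\varphi$ at $\theta$. This takes the $k$ open little disks to disjoint patches in $F$. When two labeled points collide, their annuli come to lie next to each other. So we have a continuous map of right $E_n$-modules from $H$ to the spaces of embeddings of open disks in $F$. Passing to images gives
\[ \Phi\colon N\sC_H\lra\con(F). \]
This is $\Or(n)$-equivariant. It is $S^1$-equivariant because $\varphi(y)-y$ is periodic, so that rotation by $\alpha$ replaces $\varphi(y)$ by $\varphi(y-\alpha)+\alpha$.

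On the fibers of the target maps, $\Phi$ is a disjoint union of products of the weak equivalences from the spaces $E_n(S)$ to spaces of multipatches in a ball. It remains to treat degree $0$. That is, we must show that the map $c\colon H(\uli k)\to\emb(\uli k,F)$ given by the centers of the disks is a weak equivalence.

\emph{Degree zero.} Let $A=\{a_0<\dots<a_r\}$ be a nonempty finite subset of $(0,1)$. Let $X_A$ be the space of $k$-tuples of closed disks in $F$, with disjoint interiors, which avoid $S^{n-1}\times A$ and lift to round disks in $\RR^n\smallsetminus0$. Let $X$ be the union of the $X_A$. Taking centers is a weak equivalence $X\to\emb(\uli k,F)$, as one sees by shrinking the disks. The $X_A$ are the finite intersections of the open sets $X_{\{a\}}$ which cover $X$. So the projection from
\[ \hocolim_AX_A\;\simeq\;\Big(\coprod_A\Delta^A\times X_A\Big)\Big/\!\sim \]
to $X$ is a weak equivalence.

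Cutting $F$ along $S^{n-1}\times A$ gives annuli of heights $[a_r-1,a_0]$, $[a_0,a_1]$, \dots, $[a_{r-1},a_r]$. This defines a map $X_A\to B_r(U)(\uli k)$. It is a weak equivalence, since both sides are equivalent to the configuration space of $k$ points in $r+1$ open annuli. Omitting $a_i$ corresponds to the face operator $d_i$.

The functor $A\mapsto[r]$, from the finite sets ordered by reverse inclusion to $\Delta^{\textup{op}}$, is homotopy cofinal. Indeed, for fixed $[q]$, the pairs consisting of a set $A$ and a monotone map $A\to[q]$ are the nonempty finite chains in the poset $(0,1)\times[q]$, where $(a,i)<(a',i')$ means $a<a'$ and $i\le i'$. That poset is directed, hence contractible. We obtain a weak equivalence
\[ \kappa\colon\hocolim_AX_A\lra H(\uli k). \]

At a point with barycentric coordinates $(s_i)$, the composition $c\kappa$ keeps the $S^{n-1}$-coordinates of the centers and replaces their heights $y$ by
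\[ h(y)=\frac14+\frac12\Big(y+\sum_is_i\big(\lceil y-a_i\rceil-a_i\big)\Big). \]
(Here $\ell=2$, and a gap of length $s_i$ has been inserted at the cut $a_i$.) The function $h$ is strictly increasing on the complement of $A+\ZZ$ and satisfies $h(y+1)=h(y)+1$. The same holds for its convex combinations with the identity. These define a homotopy from $c\kappa$ to the weak equivalence $\hocolim_AX_A\to X\to\emb(\uli k,F)$. Therefore $c$ is a weak equivalence.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-bundles}]
The two manifolds are total spaces of bundles on $B$ with fiber $F$ and structure group $\Or(n)\times S^1$. By hypothesis, the classifying maps become homotopic in $B\Aut(E_n)\times BS^1$. By proposition~\ref{prop-hopf} they become homotopic in $B\Aut(\con(F))$. Now apply proposition~\ref{prop-bundle}.
\end{proof}

\begin{rem}\label{rem-disc}
The $\disc$-presheaf of a smooth manifold consists of its framed configuration spaces. It refines the configuration category by remembering the tangent bundle. Knudsen and Kupers \cite{KnK} showed that it does not distinguish homeomorphic simply connected closed smooth $4$-manifolds. Krannich, Kupers and Mezher \cite{KKM} determined, in dimensions not congruent to $1$ modulo $4$, which exotic spheres are distinguished by its finite truncations. In both cases the manifolds are homeomorphic, so their configuration categories agree from the outset.

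The manifolds $M_{24a}$ for $a\ge0$ are distinguished by their $\disc$-presheaves, since their Pontryagin classes differ. Thus theorem~\ref{thm-main} shows that the tangent bundle in the splitting of \cite{BW} cannot be recovered from the configuration category, even rationally and even for closed manifolds. It does not decide whether the $\disc$-presheaf determines a closed manifold up to homeomorphism.
\end{rem}

\appendix
\section{Two lemmas used in the text}

\begin{lem}\label{lem-puppe}
Let $Y$ be a connected finite CW complex and let $j\ge3$. Let $q\colon Y\to S^j$ be a based map which is nonzero on $H_j(-;\ZZ)$. Then there is an integer $D\ge1$ with the following property. For every based space $X$ and all $a,b\in\pi_jX$ such that $aq$ and $bq$ are based homotopic, we have $Da=Db$. If $Y$ is a product of spheres and $q$ is the collapse to the top cell, then we can take $D=1$.
\end{lem}

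\begin{proof}
We can replace $Y$ by its $j$-skeleton, and assume that $q$ is constant on the $(j-1)$-skeleton $A$. Write $Y$ as the mapping cone of a based map $\alpha\colon S\to A$, where $S$ is a wedge of $(j-1)$-spheres. Then $q$ factors through a map $\bar q\colon\Sigma S\to S^j$. By the Puppe sequence,
\[ a\bar q-b\bar q=\beta\circ\Sigma\alpha \]
for some $\beta\colon\Sigma A\to X$.

Choose $z\in\pi_{j-1}S\cong H_j(Y,A)$ which is a cellular cycle and on which $q$ has positive degree. Then $\alpha z$ has zero Hurewicz image in $A$, hence also in $\Omega\Sigma A$. The Hurewicz homomorphism of a connected loop space is rationally injective. So $\Sigma(\alpha z)$ has finite order, and after replacing $z$ by a multiple we can assume that it is zero. Let $D$ be the degree of $\bar q\circ\Sigma z$. Composing the displayed equation with $\Sigma z$ gives $Da=Db$.

For a product of spheres, the attaching map of the top cell has nullhomotopic suspension. In that case $z$ can be the identity.
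\end{proof}

For the second lemma, let $E\to T$ be a bundle over a closed disk as in section~\ref{sec-con}, and let $S$ be a finite set. Let $\sP=\sP(E,S)$ be the simplicial poset of multipatches indexed by $S$, where $W\le W'$ means $W_s\subset W'_s$ for all $s\in S$. Let $\Gamma$ be the space of $S$-tuples of pointwise distinct sections of $E$. For $W\in\sP_0$ let $\Gamma_W\subset\Gamma$ consist of the tuples whose $s$-th member has image in $W_s$ for all $s$. This subset is open because $T$ is compact.

\begin{lem}\label{lem-cover}
Let $\sJ$ be a poset and $j\mapsto W(j)$ a monotone map from $\sJ$ to $\sP_0$. Suppose that for every $x\in\Gamma$, the set of all $j$ with $x\in\Gamma_{W(j)}$ is nonempty and downward directed. Then $|\sJ|\to|\sP|$ is a weak equivalence. This applies in particular to $\sJ=\sP_0$.
\end{lem}

\begin{proof}
Define a bisimplicial set $Z$ as follows. An element of $Z_{r,q}$ is a chain $W^0\ge\dots\ge W^r$ in $\sP_q$, together with a singular $q$-simplex $x$ of $\Gamma$ whose $s$-th member has graph in $W^r_s$ for all $s$. For fixed $r$, the projection from $Z$ to the nerve of $\sP$ is a trivial Kan fibration, because a patch is a trivial bundle with fiber $\RR^n$.

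For fixed $q$ and $x$, the multipatches containing $x$ form a nonempty downward directed poset. To see this, trivialize $E$, choose a Riemannian metric on the fiber and take tubes of small constant radius about the sections. It follows that the other projection $|Z|\to|\Sing\,\Gamma|$ is also a weak equivalence. The case $q=0$ shows that $\sJ=\sP_0$ satisfies the hypothesis.

Let $Z_\sJ$ be the pullback of $Z$ to the nerve of $\sJ$. Then $|Z_\sJ|\to|\sJ|$ is a weak equivalence. The map $|Z_\sJ|\to|\Sing\,\Gamma|$ is the canonical map $\hocolim_j\Gamma_{W(j)}\to\Gamma$. Such a map, for a diagram of open subsets, is a weak equivalence if for each point the indices of the subsets containing it form a weakly contractible category \cite[Thm.~A.3.1]{Lurie}. This is the case here. Hence $|Z_\sJ|\to|Z|$ is a weak equivalence, and so is $|\sJ|\to|\sP|$.
\end{proof}

\end{document}
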